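\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amscd,amssymb}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\AF}{\mathbf{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\HZ}{H\mathbf{Z}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\St}{\mathrm{St}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}
\title[Determinants, modular forms and algebraic cobordism]
{Determinant of cohomology, modular forms and the Hopkins--Morel isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

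\begin{abstract}
We prove the algebraic counterpart of the theorem of Han and Zhang on the modularity of the $\eta$-invariant. For a smooth projective spin family of relative dimension $2m-1$ over a smooth base in any characteristic, the determinants of cohomology of the Witten bundle form an integral modular form of weight $2m$ with values in the Picard group. The cobordism theorem needed for this was known only after inverting the characteristic. Our main result removes that restriction: the Hopkins--Morel map $\MGL/(a_1,a_2,\dots)\to\HZ$ is an equivalence over every base. In particular, the mod $p$ dual motivic Steenrod algebra has its conjectured additive structure in characteristic $p$. The proof uses Weil restriction along a purely inseparable covering.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $S$ be a smooth connected quasi-projective variety over a field $k$. Let $f:X\to S$ be a smooth projective morphism of relative dimension $d$, with relative tangent bundle $T$. For $V\in K_0(X)$ set
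$$\lambda(V)=\det Rf_*V\in\Pic(S),$$
the Picard group being written additively. With the notation $\widetilde V=V+V^\vee-2\,\mathrm{rk}\,V$, the Witten bundle of the family is
\begin{equation}
\Theta_q(T)=\bigotimes_{u=1}^\infty S_{q^u}(\widetilde T)\otimes\bigotimes_{v=1}^\infty\Lambda_{-q^{v-\frac12}}(\widetilde T)\in K_0(X)[[q^{\frac12}]].
\end{equation}
A spin structure is a line bundle $L$ on $X$ such that $L^2\otimes\det T$ is trivial. We denote by $M_{2m}$ the group of holomorphic modular forms of weight $2m$ over $\Gamma^0(2)$ whose expansions lie in $\ZZ[[q^{\frac12}]]$.

Suppose for a moment that $k=\mathbf C$ and $d=2m-1$. Over a loop in $S$ there lies a closed spin manifold of dimension $4m-1$. By Bismut and Freed \cite{BF}, the holonomy of the coefficients of
\begin{equation}\label{series}
\lambda\left(L\otimes\Theta_q(T)\right)\in\Pic(S)[[q^{\frac12}]]
\end{equation}
along the loop is computed by the adiabatic limit, mod $\ZZ$, of the reduced $\eta$-invariant of the Dirac operator twisted by the Witten bundle. Han and Zhang \cite{HZ2} proved that such an $\eta$-invariant is a meromorphic modular form modulo $\ZZ[[q^{\frac12}]]$, and Bunke \cite{Bu} removed the poles. Modulo rational series the statement is easy. The integral statement rests on cobordism theory, which enters \cite{HZ2} through a theorem of Hopkins, and Han and Zhang ask whether such topological input can be avoided.

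The series (\ref{series}) makes sense over any field, so one can ask whether its modularity persists when there is no underlying manifold. The Grothendieck--Riemann--Roch theorem gives modularity in $\Pic(S)\otimes\mathbf Q$. As in \cite{HZ2}, the whole problem is the torsion. Our first result settles it.

\begin{theorem}\label{t1}
Let $k$ be any field, let $d=2m-1$, and let $L$ be a spin structure. Then there are finitely many $A_j\in\Pic(S)$ and $\varphi_j\in M_{2m}$ such that
$$\lambda\left(L\otimes\Theta_q(T)\right)=\sum_j\varphi_j\,A_j\quad\text{in }\Pic(S)[[q^{\frac12}]].$$
\end{theorem}

For example, $M_2$ is generated by $1+24q^{\frac12}+\cdots$. For a family of spin curves the first relation is therefore $\lambda(L^3)+\lambda(L^{-1})=-22\,\lambda(L)$, which is of Mumford's type.

In characteristic zero, Theorem \ref{t1} can be deduced from the generalized degree formula of Levine and Morel \cite{LM}, which uses resolution of singularities. In characteristic $p$ the necessary cobordism theory has been missing, and most of this paper is devoted to supplying it.

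Let $\MGL$ be Voevodsky's algebraic cobordism spectrum \cite{V1}, and let $\HZ$ be the motivic cohomology spectrum, taken in the sense of Spitzweck \cite{S2} over a general base. Choose polynomial generators of the Lazard ring, $\LL=\ZZ[a_1,a_2,\dots]$ with $a_i\in\LL_i$. They define elements of $\MGL^{-2i,-i}$, and the orientation of $\HZ$ factors through a map
\begin{equation}\label{hm}
\MGL/(a_1,a_2,\dots)\longrightarrow\HZ.
\end{equation}
Our main result is the following.

\begin{theorem}\label{t2}
The map (\ref{hm}) is an equivalence over every field, and more generally over every base scheme.
\end{theorem}

In characteristic zero this is the theorem of Hopkins and Morel. Hoyois \cite{Ho} published a proof which also covers characteristic $p$ after inverting $p$, and Spitzweck \cite{S2} treated general bases with the residue characteristics inverted. To our knowledge the statement at the characteristic has remained open. The closest results are that of Frankland and Spitzweck \cite{FS}, who show that the expected dual Steenrod algebra is a retract of the actual one, and the constructions of Steenrod operations in characteristic $p$ by Primozic \cite{Pr} and by Annala and Elmanto \cite{AE}.

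\begin{cor}\label{c1}
Let $k$ be any field.

{\rm (i)} One has $\MGL^{2*,*}(k)\cong\LL$, and $\MGL^{2*,*}(Y)\otimes_\LL\ZZ\cong\CH^*(Y)$ for every smooth variety $Y$ over $k$.

{\rm (ii)} The slices of $\MGL$ are $s_n\MGL\simeq\Sigma^{2n,n}\HZ\otimes\LL_n$, as conjectured by Voevodsky \cite{V2}.

{\rm (iii)} For every prime $p$, including the characteristic, $H\FF_p\wedge H\FF_p$ is a free $H\FF_p$-module on the monomials of $\FF_p[\xi_1,\xi_2,\dots]\otimes\Lambda(\tau_0,\tau_1,\dots)$, where $\xi_i$ has bidegree $(2p^i-2,p^i-1)$ and $\tau_i$ has bidegree $(2p^i-1,p^i-1)$.
\end{cor}

We pass from Theorem \ref{t2} to Theorem \ref{t1} by a formula which plays the role of the Atiyah--Patodi--Singer theorem on a bounding manifold. By a \emph{characteristic class} we mean a finite sum $P(T,E)=\sum_\nu P_\nu(T)\rho_\nu(E)$. Here $\rho_\nu$ is a representation of $GL_r$, and $P_\nu$ is a symmetric power series over $\ZZ$ in the variables $1-\ell^{-1}$, where $\ell$ runs over the $K$-theoretic Chern roots of $T$. Thus $T$ may have any rank.

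\begin{theorem}\label{t3}
Let $k$ and $d$ be arbitrary, and let $E$ be a vector bundle of rank $r$ on $X$. There are finitely many $A_j\in\Pic(S)$ and smooth projective $k$-varieties $Y_j$ of dimension $d+1$, carrying vector bundles $E_j$ of rank $r$, such that
\begin{equation}\label{aps}
\lambda\left(P(T,E)\right)=\sum_j\chi\left(Y_j,P(T_{Y_j},E_j)\right)A_j
\end{equation}
for every characteristic class $P$. Moreover, if $n\in\ZZ$ and the universal expression $n\{\mathrm{ch}(P)\,\mathrm{Td}\}^{(d+1)}$ is an integral polynomial $\Psi$ in the Chern classes, then
\begin{equation}\label{drr}
n\,\lambda\left(P(T,E)\right)=f_*\Psi(T,E)\quad\text{in }\Pic(S).
\end{equation}
\end{theorem}

Formula (\ref{drr}) is an integral Riemann--Roch formula for determinants, at the level of isomorphism classes. For curves see Deligne \cite{De}, and for the rational functorial theory see \cite{EF}. In characteristic zero, Pappas \cite{Pap} proved an integral Riemann--Roch theorem in all codimensions.

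The proof of Theorem \ref{t2} in \cite{Ho} starts from the motivic Steenrod algebra, which is why it avoids $p$. We go back instead to Quillen's power operation argument \cite{Q} for complex cobordism. Quillen uses the $p$-th power of a space along a $\ZZ/p$-covering. We replace it by Weil restriction along a $\mu_p$-torsor, which is purely inseparable. This operation does not preserve properness, and it enlarges supports. However, on the extra part of the support the torsor has a rational point over every residue field. The error is therefore a transfer, and transfers are harmless in Quillen's argument. The theorem of Geisser and Levine \cite{GL} then completes the proof. We do not address the problem, raised in \cite{HZ2}, of an analytic proof for smooth manifolds.

Section 2 recalls the modular forms of Han and Zhang. Section 3 contains the power operation argument. In Section 4 we prove the results above, and in Section 5 we discuss singular bases.

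\section{Line Bundles and Modular Forms}

For a vector bundle $T$ and a line bundle $\xi$, the generalized Witten bundle of \cite{HZ1} is
\begin{equation}
\begin{split}
\Theta_q(T,\xi)=&\bigotimes_{u=1}^\infty S_{q^u}(\widetilde T)\otimes\bigotimes_{v=1}^\infty\Lambda_{-q^{v-\frac12}}(\widetilde T-2\widetilde\xi)\\
&\otimes\bigotimes_{v=1}^\infty\Lambda_{q^{v-\frac12}}(\widetilde\xi)\otimes\bigotimes_{v=1}^\infty\Lambda_{q^v}(\widetilde\xi).
\end{split}
\end{equation}
It equals $\Theta_q(T)$ when $\xi$ is trivial. Put $c=c_1(\xi)$. By \cite[Proposition 2.6]{HZ1} (cf. \cite[Section 2]{HZ2}), the part of degree $2m$ in the Chern roots and $c$ of
\begin{equation}\label{form}
\widehat A(T)\cosh\left(\frac c2\right)\mathrm{ch}\,\Theta_q(T,\xi)
\end{equation}
is a polynomial whose coefficients are modular forms of weight $2m$ over $\Gamma^0(2)$. This is an identity of theta functions, so it applies in the Chow ring over any field.

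\begin{lemma}\label{l21}
Let $Y$ be a smooth projective variety of dimension $2m$, let $L$ be any line bundle on $Y$, and put $\xi=L^2\otimes\det T_Y$. Then $\chi\left(Y,L\otimes\Theta_q(T_Y,\xi)\right)\in M_{2m}$.
\end{lemma}

\noindent{\it Proof:} The coefficients are integers. We have $\mathrm{Td}(T_Y)\,\mathrm{ch}(L)=\widehat A(T_Y)e^{c/2}$. Since $\widehat A(T_Y)$ and $\mathrm{ch}\,\Theta_q(T_Y,\xi)$ have only terms of even degree, $e^{c/2}$ may be replaced by $\cosh(c/2)$ in degree $2m$. Now apply the Hirzebruch--Riemann--Roch theorem and (\ref{form}). \ \ Q.E.D.

\section{Inseparable Coverings and Thom Classes}

In this section the ground field is $\FF_p$. Let $I=(p,a_1,a_2,\dots)\subset\LL$. We prove the following analogue of Quillen's theorem.

\begin{theorem}\label{t31}
Let $\XX$ be a compact pointed motivic space. If $w<0$, then for every $a$,
$$\widetilde{\MGL}{}^{a,w}(\XX)\subset I\cdot\widetilde{\MGL}{}^{*,*}(\XX).$$
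\end{theorem}

For a smooth variety $Y$ and a closed subset $Z$, we suppress bidegrees and write
$$h(Y)=\widetilde{\MGL}{}^{*,*}(Y_+\wedge\XX),\qquad h_Z(Y)=\widetilde{\MGL}{}^{*,*}\big((Y/(Y\setminus Z))\wedge\XX\big).$$
This theory is represented by an $\MGL$-module, so it has the usual formal properties (cf. \cite{DJK}). It satisfies the projective bundle theorem. The group $h_Z(Y)$ is the Borel--Moore homology of $Z$, which is covariant for proper maps and has localization sequences compatible with them. Push-forward satisfies the projection formula and commutes with transversal base change.

Fix $N\geq1$, and put $M=(p-1)N$ and $\PP=\PP^{M-1}$. Let
$$\overline\pi:\OO_\PP(-1)\longrightarrow\OO_\PP(-p),\qquad v\longmapsto v^{\otimes p},$$
be the map of total spaces. Let $\pi:U\to B$ be its restriction to the complements of the zero sections. Thus $U=\AF^M\setminus0$ and $B=U/\mu_p$. Both are smooth, and $\pi$ is finite, flat and radicial. Locally $\pi$ adjoins a $p$-th root of a unit, and
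\begin{equation}\label{reg}
\pi_*\OO_U=\bigoplus_{i=0}^{p-1}\OO(i),
\end{equation}
where the $\OO(i)$ are pulled back from $\PP$. Put $t=c_1(\OO(-1))$, so that $h(\PP)=h(\mathrm{pt})[t]/(t^M)$.

\begin{lemma}\label{l31}
If $g\in h(\PP)$ and $g|_B\in\pi_*h(U)$, then every coefficient of $g$ lies in $I\cdot h(\mathrm{pt})$.
\end{lemma}

\noindent{\it Proof:} The finite map $\overline\pi$ is the identity on the zero sections. It gives a map of localization sequences
$$\begin{CD}
h(\PP)@>{t}>>h(\PP)@>>>h(U)@>{\partial}>>h(\PP)\\
@| @VV{\overline\pi_*}V @VV{\pi_*}V @|\\
h(\PP)@>{[p](t)}>>h(\PP)@>>>h(B)@>{\partial}>>h(\PP),
\end{CD}$$
where $[p](t)$ is the $p$-series of the universal formal group law. By the projection formula, $\overline\pi_*$ is multiplication by $\overline\pi_*1\in\MGL^{0,0}(\PP)$. The left square, for $\XX=S^0$, gives $t\cdot\overline\pi_*1=[p](t)$. This holds for projective spaces of all dimensions, compatibly with restriction. Hence $\overline\pi_*1=[p](t)/t$, whose coefficients lie in $I$.

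Suppose that $g|_B=\pi_*z$. Then $\partial z=0$, so $z=g'|_U$ for some $g'\in h(\PP)$. Thus $g-\overline\pi_*g'$ is a multiple of $[p](t)$, and $g$ is a multiple of $[p](t)/t$. \ \ Q.E.D.

\medskip

For a Nisnevich sheaf of spaces $\mathcal F$ on smooth $\FF_p$-schemes, define a sheaf on smooth $B$-schemes by
$$(R\mathcal F)(Y)=\mathcal F(Y\times_BU).$$
This makes sense because $Y\times_BU$ is smooth over $U$. Pull-back along $Y\times_BU\to Y$ gives a natural map $\delta:\mathcal F_B\to R\mathcal F$. If $G$ is smooth and quasi-projective, then $RG$ is the Weil restriction of $G\times U$ along $\pi$, which is a smooth $B$-scheme. The next lemma is a case of the exactness of finite direct images (cf. \cite{MV} and \cite[Section 2]{BH}).

\begin{lemma}\label{l32}
The functor $R$ preserves finite products, all colimits and motivic equivalences. It therefore acts on pointed motivic spaces and commutes with quotients, smash products and simplicial suspension, compatibly with $\delta$.
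\end{lemma}

\noindent{\it Proof:} The claim on products is clear. Let $y$ be a point of a smooth $B$-scheme $Y$. As $\pi$ is finite, surjective and radicial, $Y\times_BU$ has exactly one point $y'$ over $y$, and its henselization at $y'$ is $\mathrm{Spec}(\OO^h_{Y,y})\times_BU$. So the stalk of $R\mathcal F$ at $y$ is the stalk of $\mathcal F$ at $y'$. Hence $R$ preserves colimits. Finally, $R\AF^1$ is a vector bundle over $B$, so $R$ sends the projections $\mathcal F\times\AF^1\to\mathcal F$ to motivic equivalences. \ \ Q.E.D.

\medskip

Let $W=R\AF^N$. A point of $W$ is an $N$-tuple of functions on a fibre of $\pi$. By (\ref{reg}),
$$W=\AF^N\times\overline W,\qquad\overline W=\Big(\bigoplus_{i=1}^{p-1}\OO(i)\Big)^{\oplus N},$$
and $\delta:\AF^N\times B\to W$ is the inclusion of the constant tuples. Let $C\subset W$ be the closed set of tuples which have a common zero. With $\TT^N=\AF^N/(\AF^N\setminus0)$, Lemma \ref{l32} gives
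\begin{equation}\label{RT}
R(\TT^N)=W/(W\setminus C).
\end{equation}
As a set, $\delta^{-1}(C)=0\times B$. We thus have a map
$$\delta^*:h_C(W)\longrightarrow h_{0\times B}(\AF^N\times B)\cong h(B).$$
The following lemma is the key point.

\begin{lemma}\label{l33}
The image of $\delta^*$ is contained in $\pi_*h(U)$.
\end{lemma}

\noindent{\it Proof:} Let $C'\subset W\times_BU$ be the kernel of the evaluation map to $\AF^N\times U$. It is a subbundle complementary to the constant tuples, so $C'\cong\overline W\times_BU$. The projection $\nu:C'\to C$ is finite and bijective, and its composite with $\mathrm{pr}:C\to\overline W$ is the base change of $\pi$. In particular $\mathrm{pr}$ is finite.

Let $\overline W{}^\circ$ be the complement of the zero section in $\overline W$, and let $C^\circ$ and $C'^\circ$ be its preimages. We claim that $\nu$ induces trivial residue field extensions over $C^\circ$. Let $c\in C^\circ$ have residue field $\kappa$. The base change of $\pi$ to $\kappa$ is the spectrum of a local ring $\kappa[y]/(y^p-b)$, and $c$ gives a nonzero tuple of non-units in this ring. So the ring is not a field, and $b$ is a $p$-th power in $\kappa$. Its residue field is then $\kappa$, which proves the claim.

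It follows that $\nu_*:h(C'^\circ)\to h_{C^\circ}(\AF^N\times\overline W{}^\circ)$ is an isomorphism. Indeed, over any closed subset of $C^\circ$, the map $\nu$ is an isomorphism of reduced schemes over a dense open part. One concludes by localization and noetherian induction.

Now let $\alpha\in h_C(W)$, and put $\beta=\mathrm{pr}_*\alpha\in h(\overline W)$. By base change for the smooth projection $W\to\overline W$, the restriction of $\beta$ to the zero section is $\delta^*\alpha$. By the previous paragraph, the restriction of $\beta$ to $\overline W{}^\circ$ is a push-forward from $\overline W{}^\circ\times_BU$.

The bundle $\overline W$ is a sum of $M$ line bundles $\OO(i_1),\dots,\OO(i_M)$ with all $i_l>0$. If $x_1,\dots,x_M$ are the coordinates of $\PP$, then $\sigma=(x_1^{i_1},\dots,x_M^{i_M})$ is a nowhere vanishing section. By base change for the finite flat map $\pi$, we get $\sigma^*\beta\in\pi_*h(U)$. By homotopy invariance, $\sigma^*\beta=\delta^*\alpha$. \ \ Q.E.D.

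\medskip

\noindent{\it Proof of Theorem \ref{t31}:} Let $x\in\widetilde{\MGL}{}^{a,w}(\XX)$. After a simplicial suspension of $\XX$ we may assume that $j=a-2w\geq0$. Since $\XX$ is compact, $x$ is represented unstably (cf. \cite{V1}). That is, there are a vector bundle $V$ of some rank $n$ on a Grassmannian $G$ and a map of pointed motivic spaces
$$u:\TT^N\wedge\XX\longrightarrow S^j\wedge\Th(V),\qquad N=n-w,$$
which pulls the Thom class $\mathrm{th}_V$ back to $x$. We use the constructions above with this $N$. Note that $N>n$.

The map $RV\to RG$ is a vector bundle of rank $pn$, and the open subscheme $R(V\setminus0)$ misses its zero section. This gives a map $R\,\Th(V)\to\Th(RV)$. By Lemma \ref{l32} we can form the composite
$$R(\TT^N)\wedge\XX_B\xrightarrow{1\wedge\delta}R(\TT^N\wedge\XX)\xrightarrow{Ru}S^j\wedge R\,\Th(V)\longrightarrow S^j\wedge\Th(RV).$$
By (\ref{RT}), the Thom class of $RV$ pulls back to a class $\alpha\in h_C(W)$.

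The pull-back of $RV$ along $\delta:G\times B\to RG$ is $\bigoplus_{i=0}^{p-1}V\otimes\OO(i)$, and $\delta:V\times B\to RV$ is the inclusion of the summand $i=0$. By the naturality of $\delta$, the class $\delta^*\alpha$ is therefore the pull-back to $B$ of
\begin{equation}
\St(x)=u^*\Big(\mathrm{th}_V\cdot\prod_{i=1}^{p-1}c_n\left(V\otimes\OO(i)\right)\Big)\in h(\PP).
\end{equation}
By Lemmas \ref{l33} and \ref{l31}, every coefficient of $\St(x)\in h(\mathrm{pt})[t]/(t^M)$ lies in $I\cdot h(\mathrm{pt})$.

Modulo $I$, the universal formal group law is the additive law over $\FF_p$. If $v_1,\dots,v_n$ are the Chern roots of $V$, we thus have the congruence of universal power series
$$\prod_{i=1}^{p-1}c_n\left(V\otimes\OO(i)\right)\equiv\prod_{l=1}^n\prod_{i=1}^{p-1}(v_l-it)\equiv\prod_{l=1}^n\left(v_l^{p-1}-t^{p-1}\right)\quad\mathrm{mod}\ I.$$
Since $(p-1)n<M$, we may take the coefficient of $t^{(p-1)n}$ in $\St(x)$. It is congruent to $(-1)^nx$ modulo $I\cdot h(\mathrm{pt})$. Hence $x\in I\cdot h(\mathrm{pt})$. \ \ Q.E.D.

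\begin{remark}
For an \'etale covering of degree $p$, the corresponding norm functor sends $S^1$ to a $p$-dimensional sphere. Here $R(S^1)=S^1$. This is why Theorem \ref{t31} holds for all $a$, and so applies to classes with finite coefficients in every degree.
\end{remark}

\section{Proofs of the Main Theorems}

We continue over $\FF_p$. Write $Q_r=\MGL/(a_1,\dots,a_r)$ and $Q=\mathrm{colim}\,Q_r$, and let $F$ be the fibre of $Q\to\HZ$. For a motivic spectrum $E$ and a smooth variety $Y$, let $E(Y,w)$ be the spectrum of maps from $Y_+$ to $\Sigma^{2w,w}E$, so that
$$\pi_jE(Y,w)=E^{2w-j,w}(Y).$$
For a finitely generated field $K$, define $E(K,w)$ as the colimit over smooth models. Let $\SH_{\geq n}$ refer to the homotopy $t$-structure. We use the following known results.

\begin{itemize}
\item[(A)] (Morel \cite{Mo}; see \cite{HK} for finite fields, and \cite[Sections 2, 3]{Ho}.) A homotopy sheaf which vanishes on all finitely generated fields is zero. If $E\in\SH_{\geq n}$, then $\pi_jE(K,w)=0$ for $j<w+n$, and $\pi_jE(Y,w)=0$ for $j<w+n-\dim Y$. The spectra $\MGL$, $Q_r$, $Q$ and $\HZ$ lie in $\SH_{\geq0}$.

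\item[(B)] (Levine \cite{Le}, Spitzweck \cite{S1}.) The spectrum $\MGL$ is effective, and $\MGL\to\HZ$ is its zeroth slice. As the $a_i$ have positive degree, it follows that $\Sigma^{-2,-1}F$ is effective.

\item[(C)] (Bachmann \cite[Proposition 4]{Ba}.) Let $D$ be effective. If its homotopy sheaves of weight zero all vanish, then $D=0$. If they vanish in degrees below $s$, then $D\in\SH_{\geq s}$.

\item[(D)] (Geisser--Levine \cite{GL}.) For a field $K$ of characteristic $p$, one has $H^{a,w}(K;\ZZ/p)=0$ unless $a=w\geq0$.

\item[(E)] (Hoyois \cite{Ho}.) One has $F[1/p]=0$, and (\ref{hm}) is an equivalence over $\mathbf Q$.
\end{itemize}

Fix $K$, and denote by $E_{j,w}$ the $j$-th homotopy group of the $p$-completion of $E(K,w)$. There are exact sequences
\begin{equation}\label{les}
\begin{split}
(Q_{r-1})_{j,w+r}\xrightarrow{a_r}(Q_{r-1})_{j,w}&\longrightarrow(Q_r)_{j,w}\\
&\longrightarrow(Q_{r-1})_{j-1,w+r}\xrightarrow{a_r}(Q_{r-1})_{j-1,w}.
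\end{split}
\end{equation}
By (A), $(Q_r)_{j,w}=0$ for $j<w$. The fibre of $Q_r\to Q$ lies in $\SH_{\geq r+1}$. So $(Q_r)_{j,w}=Q_{j,w}$ for large $r$, and $\MGL_{j,j}=Q_{j,j}$. By (D), $\HZ_{j,w}=0$ for $j\neq w$, and $\HZ_{j,j}$ is torsion free.

\begin{lemma}\label{l41}
Let $s$ be an integer. Assume that $Q_{j,w}\to\HZ_{j,w}$ is injective for all $j<s$ and $w\geq-1$. Then $\MGL_{s,-1}\to Q_{s,-1}$ is surjective.
\end{lemma}

\noindent{\it Proof:} We prove the following two statements by induction on $j$, for all $w\geq-1$.
\begin{itemize}
\item[(a)] If $j\leq s$, then $(Q_r)_{j,w}=\MGL_{j,w}/\sum_{i\leq r}a_i\MGL_{j,w+i}$ for all $r$.
\item[(b)] If $j<s$, then $\LL_{j-w}\otimes\MGL_{j,j}\to\MGL_{j,w}$ is an isomorphism.
\end{itemize}
For $j<-1$ all these groups vanish. Let $j\leq s$, and assume both statements for $j-1$. Then, in weights $w\geq-1$, the groups $(Q_{r-1})_{j-1,w}$ agree with the graded pieces of $\ZZ[a_r,a_{r+1},\dots]\otimes\MGL_{j-1,j-1}$. So the last map in (\ref{les}) is injective, and (a) for $j$ follows by induction on $r$.

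Now let $j<s$. By hypothesis, $Q_{j,w}=0$ for $-1\leq w<j$. By (a) and descending induction on $w$, the map in (b) is surjective. To see that it is injective, compose it with the Hurewicz map to $\HZ\wedge\MGL=\HZ[b_1,b_2,\dots]$. The result is the map
$$\LL_{j-w}\otimes Q_{j,j}\longrightarrow\ZZ[b_1,b_2,\dots]_{j-w}\otimes\HZ_{j,j},$$
which is a tensor product of two injections of torsion free groups. This proves (b). The lemma is (a) for $j=s$ and large $r$. \ \ Q.E.D.

\medskip

\noindent{\it Proof of Theorem \ref{t2}:} We first show that for all $j$ and $K$ the map
\begin{equation}\label{zero}
\pi_j(\MGL/p)(K,-1)\longrightarrow\pi_j(Q/p)(K,-1)
\end{equation}
is zero. It is a colimit of maps $\widetilde{\MGL}{}^{a,-1}(\XX)\to\widetilde Q^{a,-1}(\XX)$, where $\XX=Y_+\wedge(S^1\cup_pe^2)$ with $Y$ smooth. Multiples of the $a_i$ map to zero in $Q$. So Theorem \ref{t31} shows that the image $J$ of such a map satisfies $J=pJ$. As $p^2J=0$, we get $J=0$.

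Suppose that $F/p\neq0$. By (A) and (B), $D=\Sigma^{-2,-1}F/p$ is effective and bounded below. By (C), there is a least $s$ for which the $s$-th homotopy sheaf of $D$ of weight zero is nonzero, and $F/p\in\SH_{\geq s+1}$. By (A), we can choose $K$ with
\begin{equation}\label{nonzero}
\pi_s(F/p)(K,-1)\neq0.
\end{equation}
Again by (A), $\pi_j(F/p)(K,w)=0$ for $j<s$ and $w\geq-1$. Hence $F_{j,w}=0$ in this range, and Lemma \ref{l41} applies.

Motivic cohomology vanishes in weight $-1$, so $F(K,-1)=Q(K,-1)$. In particular $Q_{s-1,-1}=0$, and
$$\pi_s(F/p)(K,-1)=\pi_s(Q/p)(K,-1)=Q_{s,-1}/p.$$
By Lemma \ref{l41}, the map (\ref{zero}) is surjective for $j=s$. Since it is zero, this contradicts (\ref{nonzero}). Thus $F/p=0$. Together with (E), this gives $F=0$.

We have shown that (\ref{hm}) is an equivalence over every prime field. Both sides are stable under base change \cite{S2}, and pull-back to the residue fields detects equivalences over $\mathrm{Spec}\,\ZZ$ \cite[Proposition B.3]{BH}. So (\ref{hm}) is an equivalence over $\ZZ$, and hence over every base. \ \ Q.E.D.

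\medskip

From now on $k$ is any field. Smooth $k$-varieties are essentially smooth over the prime field, and the vanishing statements in (A) apply to them.

\medskip

\noindent{\it Proof of Corollary \ref{c1}:} (i) We use the sequences (\ref{les}) for the uncompleted groups $\pi_jQ_r(Y,w)$. Fix $w_0\leq0$. By (A), there is a least $j$ such that $\pi_j\MGL(Y,w)\neq0$ for some $w\geq w_0$, and for this $j$ there is a largest such $w$. The sequences then give $\pi_j\MGL(Y,w)=\pi_jQ(Y,w)=H^{2w-j,w}(Y;\ZZ)$, so $j\geq0$. Thus $\pi_j\MGL(Y,w)=0$ for all $j<0$ and all $w$. The same sequences now give
$$\MGL^{2*,*}(Y)\otimes_\LL\ZZ=Q^{2*,*}(Y)=\CH^*(Y).$$
For $Y=\mathrm{Spec}\,k$ it follows that $\LL\to\MGL^{2*,*}(k)$ is onto. It is injective because $\LL\to\ZZ[b_1,b_2,\dots]$ is.

(ii) Spitzweck \cite{S1} proves that this follows once (\ref{hm}) is an equivalence.

(iii) Choose the $a_i$ so that their images in $\FF_p[b_1,b_2,\dots]$ vanish when $i+1$ is a power of $p$, and are nonzero multiples of $b_i$ modulo decomposables otherwise (cf. \cite{Ho}). By Theorem \ref{t2},
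$$H\FF_p\wedge H\FF_p\simeq H\FF_p[b_1,b_2,\dots]/(p,a_1,a_2,\dots).$$
Dividing by the generators of the second kind leaves the free module on the monomials in $\xi_i=b_{p^i-1}$. The remaining elements $p,a_{p-1},a_{p^2-1},\dots$ act by null maps, and dividing by them contributes $\tau_0,\tau_1,\tau_2,\dots$. \ \ Q.E.D.

\medskip

\noindent{\it Proof of Theorem \ref{t3}:} Removing a closed subset of codimension at least two from $S$ does not change $\Pic(S)$. Call a class in $\MGL^{2*,*}(S)$ \emph{negligible} if it vanishes after such a removal. By (A), $\MGL^{2w,w}$ of a field is zero for $w>0$. By localization and purity at the points of codimension zero and one, every class of weight $w\geq2$ is negligible. So Corollary \ref{c1}(i) shows that, modulo negligible classes, $\MGL^{2*,*}(S)$ is generated over $\LL$ by $1$ and the classes $c_1(A)$, $A\in\Pic(S)$. Moreover $c_1$ is additive modulo negligible classes.

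Choose a line bundle $H$ on $X$ such that $H$ and $E\otimes H$ are globally generated. This gives a map $g:X\to G$ to the product of a projective space and a Grassmannian, and a vector bundle $\mathcal E$ on $G$ with $g^*\mathcal E=E$. The map $(f,g)$ is projective and defines a class $[X]\in\MGL^{2*,*}(S\times G)$.

As $G$ is cellular, this group is generated over $\MGL^{2*,*}(S)$ by the Bott--Samelson resolutions of the Schubert varieties of $G$. The ring $\LL$ is generated by the classes of projective spaces and Milnor hypersurfaces. After shrinking $S$ we therefore have
\begin{equation}\label{dec}
[X]=\sum_i\pm[Z_i]+\sum_jc_1(A_j)\,[Y_j],
\end{equation}
where $Z_i$ and $Y_j$ are smooth projective varieties mapping to $G$. By homogeneity, $\dim Z_i=d$ and $\dim Y_j=d+1$. Let $E_j$ be the pull-back of $\mathcal E$ to $Y_j$.

Let $\mathcal C$ be the multiplicative class with values in $K_0(-)[b_1,b_2,\dots]$ given on line bundles by $\mathcal C(\ell)=1+\sum_ib_i(1-\ell^{-1})^i$. By the universality of $\MGL$ \cite{PPR} and the Riemann--Roch theorem for oriented theories \cite{Pan}, there is a natural ring homomorphism $\phi:\MGL^{2*,*}(-)\to K_0(-)[b_1,b_2,\dots]$ with
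$$\phi(c_1(A))=\frac{1-A^{-1}}{\mathcal C(A)},\qquad\phi(e_*1)=e_*\,\mathcal C(T_e).$$
Here $e$ is any projective map of smooth varieties and $T_e$ is its virtual tangent bundle.

Let $\rho$ be a representation of $GL_r$. Apply $\phi$ to (\ref{dec}), multiply by $\mathcal C(T_G)\rho(\mathcal E)$, and push forward to $S$. We get
$$Rf_*\left(\mathcal C(T)\rho(E)\right)=\gamma+\sum_j\frac{1-A_j^{-1}}{\mathcal C(A_j)}\,\chi\left(Y_j,\mathcal C(T_{Y_j})\rho(E_j)\right)$$
with $\gamma\in\ZZ[b_1,b_2,\dots]$. The determinant vanishes on $1$ and on $(1-A^{-1})^i$ for $i\geq2$, and it sends $1-A^{-1}$ to $A$. This proves (\ref{aps}) for each coefficient of $\mathcal C(T)\rho(E)$.

The coefficients of $\mathcal C$ are the monomial symmetric functions in the variables $1-\ell^{-1}$. Those of large degree vanish on $X$ and on the $Y_j$. Hence (\ref{aps}) holds for all $P$.

The same argument applies to $\CH^*(-)[b_1,b_2,\dots]$, with $\mathcal C(\ell)=1+\sum_ib_ic_1(\ell)^i$ and with monomials in the Chern classes of $\mathcal E$ in place of $\rho(\mathcal E)$. In codimension one it gives
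$$f_*\Psi(T,E)=\sum_j\deg\Psi(T_{Y_j},E_j)\,A_j.$$
Comparing this with (\ref{aps}) by the Hirzebruch--Riemann--Roch theorem on the $Y_j$, we obtain (\ref{drr}). \ \ Q.E.D.

\medskip

\noindent{\it Proof of Theorem \ref{t1}:} Apply Theorem \ref{t3} with $E=L$, taking for $P$ the coefficients of
$$L\otimes\Theta_q\left(T,L^2\otimes\det T\right).$$
On $X$ this series equals $L\otimes\Theta_q(T)$. The varieties $Y_j$ need not be spin. Nevertheless, by Lemma \ref{l21}, the Euler characteristic $\varphi_j$ of the series on $Y_j$ lies in $M_{2m}$. \ \ Q.E.D.

\begin{remark}
The proof gives the modularity of $\lambda\left(L\otimes\Theta_q(T,L^2\otimes\det T)\right)$ for every line bundle $L$ on $X$. No spin condition is needed in this form.
\end{remark}

\section{The case of singular bases}

Theorem \ref{t2} holds over any base, while Theorems \ref{t1} and \ref{t3} have been proved only for smooth $S$. Moduli spaces of varieties are often singular or non-reduced, and the determinant of cohomology is still defined on them. This suggests the following statement, which we have not proved.

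\medskip

\noindent{\bf Conjecture 5.1.} {\it Theorem \ref{t1} holds for smooth projective spin families over any noetherian scheme $S$.}

\medskip

The spectrum $\MGL$ does not distinguish $S$ from its reduction, whereas the Picard group does. A proof along the present lines would therefore need a version of Theorem \ref{t31} without $\AF^1$-invariance.

\end{document}
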